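# Higher order Fourier analysis on arbitrary finite groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Szegedy's fundamental theorem decomposes the $k$-th Fourier $\sigma$-algebra of an ultraproduct of finite abelian groups into rank one modules. We prove that for $k\ge2$ it holds for arbitrary finite groups. We deduce a higher order Jordan theorem: the $U^{k+1}$ norm of a finite group only sees quotients with a bounded index nilpotent subgroup of class at most $2k-2$, and this class is optimal. We then prove an inverse theorem, in terms of nilsequences, for all Gowers norms on all finite groups. For $U^3$ the nilsequences have degree 2. For $k\ge3$ the degree $k$ of the abelian theory no longer suffices.

## 1. Introduction

For a function $f$ on a finite group $G$, the Gowers norm is the box norm of $f(x_1\cdots x_n)$:
$$\|f\|_{U^n}^{2^n}=\mathbb E_{x_{i,j}\in G}\prod_{v\in\{0,1\}^n}\mathcal C^{|v|}f(x_{1,v_1}\cdots x_{n,v_n}),$$
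where $\mathcal C$ is complex conjugation. Write $R_hf(x)=f(xh)$ and $L_gf(x)=f(g^{-1}x)$.

Let $\mathbf G$ be an ultraproduct of finite groups, with its Loeb measure. All $\sigma$-algebras are taken modulo null sets. Following [S1], let $\mathcal F_0$ be trivial, and let $\mathcal F_k$ be the join of all right invariant $\sigma$-algebras generated by $\mathcal F_{k-1}$ and countably many further sets. A *character of order $k$* is a measurable $\phi$ with $|\phi|=1$ such that $\bar\phi R_h\phi$ is $\mathcal F_{k-1}$-measurable for every $h\in\mathbf G$.

### Previous results

The main theorem of Szegedy [S1] says that if $\mathbf G$ is abelian, then $L^2(\mathcal F_k)$ is the orthogonal sum of the rank one modules $\phi L^2(\mathcal F_{k-1})$. For noncommutative groups, [S1] only announces that the $\mathcal F_k$ are isometric extensions of each other, which allows modules of any finite rank.

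The abelian theory has since gone much further. Inverse theorems were proved for the integers by Green, Tao and Ziegler [GTZ], and for $\mathbb F_p^n$ by Tao and Ziegler [TZ]. Szegedy [S2] and Candela and Szegedy [CS] treated all compact abelian groups using nilspaces. Jamneshan and Tao [JT] conjectured that nilsequences of degree $k$ suffice for $U^{k+1}$ on every finite abelian group, and proved this for $k=2$. The bounded exponent case was settled in [JST], and the full conjecture by Candela, González-Sánchez and Szegedy [CGS] in November 2026.

Much less is known without commutativity.

- The theorem of [CS] covers nilpotent groups, but for different seminorms, defined by Host–Kra cube groups.
- Szegedy [S3] defined the norms above on all compact groups. He also introduced axiomatic "groupspaces" and proved that their higher structure groups are abelian.
- For matrix valued functions, Gowers and Hatami [GH] treated $U^2$. Jamneshan and Thom [JTh] treated higher norms in the 99% regime on perfect groups of bounded commutator width.

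I know of no earlier inverse theorem for $U^3$, or any higher norm, on general finite groups.

### New results

**Theorem A.** *Let $\mathbf G$ be an ultraproduct of arbitrary finite groups and let $k\ge2$. The spaces $\phi L^2(\mathcal F_{k-1})$, for $\phi$ a character of order $k$, are pairwise equal or orthogonal, and their closed span is $L^2(\mathcal F_k)$. Moreover, for each such $\phi$, the function $\bar\phi L_g\phi$ is $\mathcal F_{k-1}$-measurable for all $g$ in an internal subgroup of finite index.*

This fails for $k=1$, as the group $S_3$ shows. So irreducible modules of rank greater than one occur only at the first level.

For $N\lhd G$ put $P_Nf=\mathbb E_{n\in N}L_nf$. Let $\gamma_1H=H$ and $\gamma_{j+1}H=[\gamma_jH,H]$. Set
$$c(1)=s(1)=1,\qquad c(k)=2k-2,\quad s(k)=k(2k-3)\quad(k\ge2).$$

**Theorem B.** *For all $k\ge1$ and $\varepsilon>0$ there is $C$ with the following property. For every finite group $G$ and every $f:G\to\mathbb C$ with $|f|\le1$, there is $H\lhd G$ of index at most $C$ such that*
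$$\|f-P_{\gamma_{c(k)+1}H}f\|_{U^{k+1}}\le\varepsilon .$$

Call a map from a group to a filtered nilmanifold *polynomial* if it sends the Host–Kra cubes of the lower central series to cubes (see Section 6).

**Theorem C.** *For all $k\ge1$ and $\delta>0$ there are $M$ and a finite list of filtered nilmanifolds of degree at most $s(k)$, with Riemannian metrics, such that the following holds. Let $G$ be a finite group, $|f|\le1$ and $\|f\|_{U^{k+1}}\ge\delta$. Then*
$$\big|\mathbb E_{y\in H}f(ay)\overline{F(g(y))}\big|\ge1/M$$
*for some $H\lhd G$ of index at most $M$, some $a\in G$, some $X$ in the list, some polynomial map $g:H/\gamma_{c(k)+1}H\to X$, and some $M$-Lipschitz $F:X\to\mathbb C$ with $|F|\le1$. For groups of nilpotency class at most $r$, one may replace $s(k)$ by $kr$.*

Conversely, such a correlation in degree $s$ forces a large $U^{s+1}$ norm (Remark 6.3). Since $s(2)=2$, Theorem C characterizes the functions of large $U^3$ norm on all finite groups.

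**Theorem D.** *Let $k\ge2$. For every $C$ there are a finite 2-group $G$ and $f:G\to\{\pm1\}$ with $\|f\|_{U^{k+1}}\ge2^{-\binom{2k-3}{k}}$ and the following property. For every subgroup $H$ of index at most $C$, some $z\in\gamma_{2k-2}H$ is central in $G$ and satisfies $f(zx)=-f(x)$ for all $x$.*

*Consequently $c(k)$ is optimal in Theorem B, and Theorem C is false for every degree below $2k-2$. In particular it is false with degree $k$ when $k\ge3$.*

Theorems A, B and D use no earlier inverse theorem. Theorem C uses [CS] and [CGS] in its last step. The constants in Theorems B and C are not explicit. For $k\ge3$, I have not determined the best degree in Theorem C; it lies between $2k-2$ and $k(2k-3)$.

## 2. The Fourier $\sigma$-algebras

*Internal* sets, subgroups and functions are ultraproducts of such objects. Bounded internal functions are identified with their standard parts when we integrate. We use these standard facts about Loeb measure (see for example [ES]):

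- Every bounded measurable function agrees a.e. with an internal one.
- Every set of positive measure contains an internal set of positive measure.
- Fubini's theorem holds for the Loeb measure of a product.
- A countable cover of an internal set by internal sets has a finite subcover (*saturation*).

By Fubini's theorem, a function fixed by every $R_h$ is constant a.e.

Let $\Lambda_n((f_v))$ be the average defining $\|f\|_{U^n}^{2^n}$, with a separate function $f_v$ at each vertex. The usual Cauchy–Schwarz inequalities for box norms give
$$|\Lambda_n((f_v))|\le\prod_v\|f_v\|_{U^n},\qquad \Big|\mathbb E\, f(x_1\cdots x_n)\prod_{i=1}^n u_i\Big|\le\|f\|_{U^n},\tag{1}$$
where $|u_i|\le1$ and $u_i$ does not depend on $x_i$. The norms are invariant under both translations. Fixing the last or the first pair of variables gives
$$\Lambda_{n+1}((f_v))=\mathbb E_{a,b}\Lambda_n\big((R_af_{v0}\overline{R_bf_{v1}})_v\big)=\mathbb E_{a,b}\Lambda_n\big((L_af_{0v}\overline{L_bf_{1v}})_v\big).\tag{2}$$
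All of this holds on $\mathbf G$.

The next lemma is a version of the "projection property" of [S1].

**Lemma 2.1.** *Let $X,Y$ be ultraproducts of finite sets. Let $\mathcal D$ be an internal family of 1-bounded functions on $X$, containing 1 and closed under conjugation, and let $\mathcal S$ be the $\sigma$-algebra it generates. For every bounded internal $F$ on $X\times Y$ there is a measurable $\tilde F$ with $\tilde F(\cdot,y)=E(F(\cdot,y)|\mathcal S)$ for a.e. $y$.*

*Moreover, $\tilde F$ is measurable in the $\sigma$-algebra generated by internal functions of $y$ and internal functions $u$ with $u(\cdot,y)\in\mathcal D$ for all $y$.*

*Proof.* Let $\mathcal D_m$ consist of the sums of $m$ terms, each a scalar of modulus at most $m$ times a product of $m$ members of $\mathcal D$. These families are internal and increasing, and their union is dense in $L^2(\mathcal S)$.

Choose internally, for each $y$, such an expression $F_m(\cdot,y)\in\mathcal D_m$ whose $L^2$ distance to $F(\cdot,y)$ is within $1/m$ of the infimum. Then $F_m(\cdot,y)\to E(F(\cdot,y)|\mathcal S)$ in $L^2(X)$ for every $y$, with uniformly bounded norms. By Fubini's theorem and dominated convergence, $F_m$ converges in $L^2(X\times Y)$. Take $\tilde F$ to be the limit. ∎

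The rest of this section adapts the Furstenberg–Zimmer theory of isometric extensions [F, Z].

Let $\mathcal B$ be a right invariant $\sigma$-algebra and $E=E(\cdot|\mathcal B)$. A *module* is a closed subspace of $L^2(\mathbf G)$ stable under multiplication by $L^\infty(\mathcal B)$. It is *invariant* if it is stable under all $R_h$. If a bounded operator $S$ between modules commutes with $L^\infty(\mathcal B)$, then testing against $L^\infty(\mathcal B)$ gives
$$E(Sf\cdot\bar u)=E(f\cdot\overline{S^*u}).\tag{3}$$
Similarly, $f$ is orthogonal to the module generated by $u$ exactly when $E(f\bar u)=0$.

A *frame* is a row $v=(v_1,\dots,v_d)$ with $E(v_i\bar v_j)=\delta_{ij}$. It generates a module isometric to $L^2(\mathcal B)^d$, said to have *rank* $d$. The projection onto this module is $f\mapsto\sum_i v_iE(\bar v_if)$. Every frame inside it has size at most $d$, because its coordinate matrix has orthonormal columns a.e.

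**Lemma 2.2.** *An invariant module $W$ whose frames have bounded size has finite rank.*

*Proof.* Take a frame $v$ of maximal size $d\ge0$. Suppose $0\ne w\in W$ is orthogonal to the module generated by $v$. Let $A=\{E|w|^2>0\}$. Then $(1_Av,\,1_Aw/(E|w|^2)^{1/2})$ is a $(d+1)$-tuple in $W$ that satisfies the frame equations on $A$.

Countably many right translates of $A$ cover $\mathbf G$ a.e., since a countable union of translates with maximal measure is invariant. Translate the tuple and patch the translates along a $\mathcal B$-measurable partition. This gives a frame of size $d+1$, a contradiction. ∎

In particular, an invariant module of finite rank is a finite orthogonal sum of *irreducible* ones, meaning minimal nonzero invariant modules.

**Proposition 2.3.** *For every $k\ge0$:*

1. *A bounded $f$ has $\|f\|_{U^{k+1}}=0$ if and only if $E(f|\mathcal F_k)=0$.*
2. *$\mathcal F_k$ is invariant under left and right translations, and is generated by a family $\mathcal D$ as in Lemma 2.1.*
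3. *If $k\ge1$, then $L^2(\mathcal F_k)$ is the closed span of the invariant modules of finite rank over $\mathcal F_{k-1}$.*

*Proof.* First, part 1 implies part 2. Invariance follows from that of the norm. For internal $u$ with $|u|\le1$, define the dual function $Du$ by $\langle f,Du\rangle=\Lambda_{k+1}(f,u,\dots,u)$. These functions form a family as in Lemma 2.1. By (1) and part 1, the $\sigma$-algebra $\mathcal S$ they generate lies in $\mathcal F_k$. If $u$ is 1-bounded and $\mathcal F_k$-measurable with $E(u|\mathcal S)=0$, then $\|u\|_{U^{k+1}}^{2^{k+1}}=\langle u,Du\rangle=0$, so $u=0$. Hence $\mathcal S=\mathcal F_k$.

Part 1 is clear for $k=0$. Let $k\ge1$, assume the proposition for $k-1$, and take $\mathcal B=\mathcal F_{k-1}$. We show that the following are equivalent for $f\in L^2(\mathbf G)$:

- (i) $f\perp L^2(\mathcal F_k)$;
- (ii) $f$ is orthogonal to all invariant modules of finite rank;
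- (iii) for every bounded $w$, we have $E(f\overline{R_hw})=0$ for a.e. $h$.

(i)⇒(ii). A frame generating an invariant module, together with $\mathcal B$, generates a right invariant $\sigma$-algebra. So the module lies in $L^2(\mathcal F_k)$.

(ii)⇒(iii). Let $|w|\le1$. Define an operator $0\le S\le1$ by
$$\langle Su,u'\rangle=\int\big\langle E(u\overline{R_hw}),E(u'\overline{R_hw})\big\rangle\,dh .$$
The integrand is measurable by Lemma 2.1 and approximation. The operator commutes with $L^\infty(\mathcal B)$ and with right translations. So for $\eta>0$ its spectral subspace for $[\eta,1]$ is an invariant module. A frame $(v_1,\dots,v_d)$ in that subspace satisfies, by Bessel's inequality,
$$\eta d\le\sum_i\langle Sv_i,v_i\rangle=\int\sum_i\|E(\bar v_iR_hw)\|_2^2\,dh\le1.$$
By Lemma 2.2 the subspace has finite rank. Thus (ii) gives $Sf=0$, which is (iii).

(iii)⇒(i). Let $\mathcal H$ be right invariant and generated by $\mathcal B$ and a countable Boolean algebra, with indicator functions $w_j$. Choose one $h$ with $E(f\overline{R_hw_j})=0$ for all $j$. The $R_hw_j$ generate $L^2(\mathcal H)$ as a module, so $f\perp L^2(\mathcal H)$. These $\mathcal H$ form a directed family generating $\mathcal F_k$.

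This proves part 3. For bounded $f$, condition (iii) with $w=f$ gives $\|f\|_{U^{k+1}}=0$, by (2) and induction. Conversely, (1) and (2) give
$$\int\|f\overline{R_hw}\|_{U^k}^{2^k}\,dh\le(\|f\|_{U^{k+1}}\|w\|_{U^{k+1}})^{2^k},$$
so $\|f\|_{U^{k+1}}=0$ implies (iii). ∎

## 3. Proof of Theorem A

Fix $k\ge2$ and $\mathcal B=\mathcal F_{k-1}$. A *morphism* of invariant modules is a bounded operator commuting with $L^\infty(\mathcal B)$ and all $R_h$.

The abelian proof in [S1], which follows Host and Kra [HK], takes commutators of actions on two edges of a cube. It uses the symmetry between the directions of the cube, which is lost here. We use one left edge and one right edge, and then relate the two kinds of operators through $\mathcal F_1$. This is in the spirit of the Eckmann–Hilton argument in [S3].

**Step 1. If $V$ is invariant of rank $d$, the morphisms $V\to L^2(\mathbf G)$ form a space of dimension $d$.**

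Let $v$ be a generating frame. Then $R_hv=v\kappa_h$, where $\kappa_h$ is a $\mathcal B$-measurable unitary matrix with entries $E(\bar v_iR_hv_j)$, and $\kappa_{hh'}=\kappa_h\cdot R_h\kappa_{h'}$. In particular $|v|$ is constant, so $v$ is bounded.

By Lemma 2.1 there is a measurable $\kappa(x,h)$ with $\kappa(\cdot,h)=\kappa_h$ for a.e. $h$. It satisfies $\kappa(x,hh')=\kappa(x,h)\kappa(xh,h')$ for a.e. $(x,h,h')$. By Fubini's theorem, for a suitable $x_0$ the unitary matrix function $U(y)=\kappa(x_0,x_0^{-1}y)$ satisfies $R_hU=U\kappa_h$ for a.e. $h$. The set of such $h$ is conull and closed under products, so it is all of $\mathbf G$.

If a row $r$ satisfies $R_hr=r\kappa_h$ for all $h$, then $rU^{-1}$ is invariant and hence constant. So these rows form the $d$-dimensional space $\mathbb C^dU$, and they are bounded. They correspond bijectively to morphisms, by $vb\mapsto rb$ for columns $b\in L^2(\mathcal B)^d$.

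**Step 2. A two-sided module.**

Now let $V$ be irreducible of rank $d$, and let $\tilde V$ be the span of the images of all morphisms $V\to L^2(\mathbf G)$. By Schur's lemma, $J'^*J$ is a scalar for any two such morphisms. So $\tilde V$ is an orthogonal sum of $d$ copies of $V$. It has finite rank and lies in $L^2(\mathcal F_k)$.

Schur's lemma also shows that two spaces $\tilde V,\tilde V'$ are equal or orthogonal. Conjugation by $L_g$ preserves morphisms, so $L_g\tilde V=\widetilde{L_gV}$.

We have $\|v_1\|_{U^{k+1}}>0$. By (2) and Proposition 2.3, $E(v_1\overline{L_gv_1})\ne0$ for all $g$ in an internal set $A$ of positive measure. So $A$ lies in the subgroup
$$\mathbf G_V=\{g:L_g\tilde V=\tilde V\}.$$
A maximal family of disjoint translates $g_iA$ with $g_i\in\mathbf G_V$ is finite, and $\mathbf G_V=\bigcup_i g_iAA^{-1}$. Hence $\mathbf G_V$ is internal, of positive measure, and of finite index.

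It follows that $W=\sum_gL_g\tilde V$ has finite rank and is invariant under both translations.

Consider bounded operators on $W$ that commute with $L^\infty(\mathcal B)$. In a frame they are matrices over $L^\infty(\mathcal B)$, so they preserve boundedness of functions. Let $\mathcal R$ be the algebra of those commuting with all $R_h$, and $\mathcal L$ the algebra of those commuting with all $L_g$. Both are closed under adjoints. By Step 1, $\mathcal R$ is finite dimensional.

**Step 3. $\mathcal R$ commutes with $\mathcal L$.**

Let $S\in\mathcal R$ and $T\in\mathcal L$, let $f\in W$ be bounded, and put $u=(ST-TS)f$. For bounded $f_0,f_1,f_2\in W$, let $\Lambda(f_0,f_1,f_2)$ denote $\Lambda_{k+1}$ with $f_0,f_1,f_2$ at the vertices $0,e_1,e_{k+1}$ and $u$ at all other vertices.

By (2), (1) and Proposition 2.3, this depends on $(f_0,f_2)$ only through the functions $E(R_af_0\overline{R_bf_2})$. It depends on $(f_0,f_1)$ only through the functions $E(L_af_0\overline{L_bf_1})$. So (3) gives
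$$\Lambda(Sf_0,f_1,f_2)=\Lambda(f_0,f_1,S^*f_2),\qquad\Lambda(Tf_0,f_1,f_2)=\Lambda(f_0,T^*f_1,f_2).$$
Therefore
$$\Lambda(STf,u,u)=\Lambda(f,T^*u,S^*u)=\Lambda(TSf,u,u).$$
This says that $\|u\|_{U^{k+1}}=0$. As $u$ is $\mathcal F_k$-measurable, $u=0$. Bounded functions are dense in $W$, so $ST=TS$.

**Step 4. $\mathcal R$ is commutative.**

Let $(S_i)$ be a basis of $\mathcal R$, and write $L_gS_iL_g^{-1}=\sum_j\tau_{ji}(g)S_j$. Then $\tau$ is a bounded matrix representation of $\mathbf G$.

It is also measurable. Indeed, if $(w_l)$ is a generating frame of $W$ and $f,f'\in W$ are bounded, then
$$\langle L_gS_iL_g^{-1}f,f'\rangle=\sum_l\int E(\bar w_lL_g^{-1}f)\,S_iw_l\,\overline{L_g^{-1}f'}$$
is measurable in $g$ by Lemma 2.1, and the functionals $S\mapsto\langle Sf,f'\rangle$ span the dual of $\mathcal R$.

The entries of $\tau$ span a finite dimensional right invariant space, so they are $\mathcal F_1$-measurable. Since $k\ge2$, they belong to $L^\infty(\mathcal B)$. The same holds for the entries of $\tau^{-1}$.

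Define $T_if(x)=\sum_j\tau_{ji}(x)\,S_jf(x)$. Then
$$L_gT_iL_g^{-1}f(x)=\sum_{j,l}\tau_{lj}(g)\tau_{ji}(g^{-1}x)\,S_lf(x)=T_if(x),$$
so $T_i\in\mathcal L$. Inverting $\tau$ writes each $S_j$ as an $L^\infty(\mathcal B)$-combination of the $T_i$. By Step 3, $S_j$ commutes with all of $\mathcal R$.

**Step 5. Conclusion.**

The projection $P$ onto $V$ belongs to $\mathcal R$, and so does $JP$ for every morphism $J:V\to L^2(\mathbf G)$. These operators commute, so $J$ maps $V$ into $V$. By Schur's lemma $J$ is a scalar. Step 1 now gives $d=1$.

Thus $V=\tilde V=\phi L^2(\mathcal B)$, where $|\phi|=1$ and $\bar\phi R_h\phi=\kappa_h$ is $\mathcal B$-measurable. So $\phi$ is a character of order $k$. Conversely, every character generates an irreducible module of rank one. Spanning follows from Proposition 2.3. Orthogonality and the statement about $L_g$ follow from Step 2. ∎

## 4. Finding one subgroup for all derivatives

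In proving Theorem B by induction, we will know the conclusion for each derivative of a character, with a subgroup that depends on the derivative. This section finds one subgroup for all derivatives, at the cost of one extra commutator. All groups in this section are finite.

For $N\lhd G$ put $\Delta(f,N)=\|f-P_Nf\|_2$. This is increasing in $N$ and unchanged by translating $f$. Since $P_{NN'}=P_NP_{N'}$,
$$\Delta(f,NN')\le\Delta(f,N)+\Delta(f,N').\tag{4}$$
An *eigenfunction of $N$* is a function $p$ with $L_np=\chi(n)p$ for a linear character $\chi$ of $N$.

Fix a unimodular $\phi$ on $G$, a subgroup $\Gamma\le G$, and a side $T\in\{L,R\}$. Put $\psi_h=\bar\phi\,T_h\phi$ for $h\in\Gamma$. Then $T_t\psi_h=\bar\psi_t\psi_{th}$. Comparing this with $\overline{P_N\psi_t}\,P_N\psi_{th}$ gives
$$\Delta(\psi_h,N)\le\Delta(\psi_t,N)+\Delta(\psi_{th},N).\tag{5}$$

**Lemma 4.1.** *Let $K_t\lhd G$ have index at most $C$ for each $t\in\Gamma$. There is $H'\lhd G$ of index $O_C(1)$ such that for every $h\in\Gamma$, some $t\in\Gamma$ satisfies*
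$$H'\le K_hK_t\cap K_hK_{th}.$$

*Proof.* Call a normal subgroup *popular* if it contains $K_t$ for at least a proportion $2^{-C-1}$ of all $t$. Each $K_t$ lies in at most $2^C$ subgroups. So there are at most $2^{2C+1}$ popular subgroups, each of index at most $C$. Let $H'$ be their intersection.

Fix $h$. If $K_hK_t$ is not popular, then $K_t$ lies in one of the at most $2^C$ unpopular normal subgroups containing $K_h$. This happens for fewer than half of all $t$. The same is true of $K_hK_{th}$, so both are popular for some $t$. ∎

For normal subgroups $A_i$, the iterated commutator $[A_1,\dots,A_n]$ is normal and distributes over products in each slot. Fix $n$. For normal subgroups $K\le H$ of $G$, let $\Pi_b(H,K)$ be the product of all such commutators with $K$ in $b$ slots and $H$ in the others. Thus $\Pi_0(H,K)=\gamma_nH$.

**Lemma 4.2.** *Let $1\le b<n$. Suppose that $K_h\le H$ are normal subgroups of $G$ of index at most $C$, and that $\Delta(\psi_h,\Pi_b(H,K_h))\le\varepsilon$ for all $h\in\Gamma$. Then there are normal subgroups $K'_h\le H'$ of index $O_C(1)$ with $\Delta(\psi_h,\Pi_{b-1}(H',K'_h))\le3\varepsilon$ for all $h\in\Gamma$.*

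*Proof.* Take $H'$ from Lemma 4.1, and note that $H'\le H$. Given $h$, take the corresponding $t$ and put $K'_h=H'\cap K_h\cap K_t\cap K_{th}$.

Each commutator defining $\Pi_{b-1}(H',K'_h)$ has $H'$ in at least two slots. Enlarge one of these to $K_hK_t$ and another to $K_hK_{th}$, and expand into four commutators. The three that receive a new entry $K_h$ lie in $\Pi_b(H,K_h)$. The fourth has $b$ entries inside $K_t$ and $b$ entries inside $K_{th}$. So it lies in
$$N=\Pi_b(H,K_t)\cap\Pi_b(H,K_{th}).$$
Hence $\Pi_{b-1}(H',K'_h)\le\Pi_b(H,K_h)N$. By (5), $\Delta(\psi_h,N)\le2\varepsilon$. Now apply (4). ∎

**Proposition 4.3.** *Let $K_h\lhd G$ have index at most $C$ for each $h\in\Gamma$.*

*(a) Suppose $\Delta(\psi_h,\gamma_jK_h)\le\varepsilon$ for all $h$. Then some $H\lhd G$ of index $O_{C,j}(1)$ satisfies $\Delta(\psi_h,\gamma_{j+1}H)\le3^j\varepsilon$ for all $h$.*

*(b) Suppose $\|\psi_h-p_h\|_2\le\varepsilon$ for all $h$, where $|p_h|\le2$ and $p_h$ is a sum of at most $C$ eigenfunctions of $K_h$. Then some $H\lhd G$ of index $O_C(1)$ satisfies $\Delta(\psi_h,\gamma_2H)\le12\varepsilon$ for all $h$.*

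*Proof.* (a) Take $n=j+1$. Since $K_h$ is normal, $\Pi_j(G,K_h)\le\gamma_jK_h$. Apply Lemma 4.2 for $b=j,j-1,\dots,1$.

(b) Take $H'$ from Lemma 4.1. Fix $h$ and the corresponding $t$, and put $K=K_h\cap K_t\cap K_{th}$. Let $X$ be the group of linear characters of $K$, written additively, with $G$ acting by conjugation. For $u\in\{h,t,th\}$, the characters fixed by $K_u$ form a $G$-submodule $X_u$. An eigenfunction of $K_u$, or a translate of one, is an eigenfunction of $K$ with character in $X_u$.

Let $\pi$ be the orthogonal projection onto the sum of the eigenspaces of $K$ with character in $X_t+X_{th}$. The function $T_t^{-1}(\bar p_tp_{th})$ lies in the range of $\pi$ and is within $3\varepsilon$ of $\psi_h$. Hence
$$\|\psi_h-\pi p_h\|_2\le4\varepsilon.$$
Also, $\pi p_h$ is a sum of at most $C$ eigenfunctions of $K$, with characters $\chi\in X_h\cap(X_t+X_{th})$.

Fix such a $\chi$ and let $g,g'\in H'$. Choose $a\in K_t\cap gK_h$ and $a'\in K_{th}\cap g'K_h$. The operator $(a-1)(a'-1)$ kills both $X_t$ and $X_{th}$, so
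$$(g-1)(g'-1)\chi=(a-1)(a'-1)\chi=0.$$
Thus $g\mapsto(g-1)\chi$ is a homomorphism $H'\to X$. Its image has at most $C$ elements, because $K_h$ fixes $\chi$. So each character in the image has a kernel of index at most $C$ in $K$.

Intersect $H'\cap K$ with all these kernels, for all the characters $\chi$ above, and let $K'_h$ be the normal core in $G$ of the result. It has index $O_C(1)$, and every $\chi$ is trivial on $[H',K'_h]$. Therefore $\Delta(\psi_h,[H',K'_h])\le4\varepsilon$. Apply Lemma 4.2 with $n=2$ and $b=1$. ∎

**Lemma 4.4.** *Let $N\le H$ be normal in $G$ and let $\varepsilon<1/3$. Suppose that $\Delta(\bar\phi R_h\phi,N)\le\varepsilon$ for all $h\in G$, and $\Delta(\bar\phi L_g\phi,N)\le\varepsilon$ for all $g\in H$. Then there is a linear character $\chi$ of $N$, trivial on $[N,H]$, such that $\phi_\chi=\mathbb E_{n\in N}\bar\chi(n)L_n\phi$ satisfies $\|\phi-\phi_\chi\|_2\le\varepsilon$.*

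*Proof.* Write $\phi=\sum_\rho\phi_\rho$ in isotypic components for the left action of $N$. Expanding the square and using Schur orthogonality,
$$1-\varepsilon^2\le\mathbb E_h\|P_N(\bar\phi R_h\phi)\|_2^2=\mathbb E_{n\in N}|\langle L_n\phi,\phi\rangle|^2\le\sum_\rho\frac{\|\phi_\rho\|_2^4}{\dim\rho}\le\max_\rho\frac{\|\phi_\rho\|_2^2}{\dim\rho}.$$
So the maximizing $\rho$ is a linear character $\chi$, and $\|\phi-\phi_\chi\|_2\le\varepsilon$.

Suppose $g\in H$ does not fix $\chi$. Then $P_N(\bar\phi_\chi L_g\phi_\chi)=0$, so $\|P_N(\bar\phi L_g\phi)\|_2\le2\varepsilon$. This gives $1=\|\bar\phi L_g\phi\|_2\le3\varepsilon$, a contradiction. ∎

## 5. Proof of Theorem B

Let $\mathfrak H$ be the set of internal normal subgroups of finite index in $\mathbf G$. It is closed under finite intersections. Commutator subgroups, eigenfunctions and the averages $P_N$ are understood internally. Each $P_N$ extends to an orthogonal projection on $L^2(\mathbf G)$.

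**Proposition 5.1.** *Let $k\ge1$ and $c=c(k)$. Consider the bounded internal $\mathcal F_k$-measurable functions that, for some $H\in\mathfrak H$, are eigenfunctions of $\gamma_cH$ with character trivial on $\gamma_{c+1}H$. They span a dense subspace of $L^2(\mathcal F_k)$. In particular,*
$$\inf_{H\in\mathfrak H}\Delta(u,\gamma_{c+1}H)=0\qquad\text{for all }u\in L^2(\mathcal F_k).\tag{6}$$

*Proof.* **The case $k=1$.** Let $\mathcal A$ be the span of the bounded eigenfunctions of members of $\mathfrak H$. It is an algebra closed under conjugation, so its closure is $L^2(\mathcal S)$ for a $\sigma$-algebra $\mathcal S$. Each eigenspace is finite dimensional and right invariant, so $\mathcal S\subseteq\mathcal F_1$.

On a finite group, put $\hat u(\rho)=\mathbb E_xu(x)\rho(x)$ for irreducible unitary $\rho$. Then
$$\|u\|_{U^2}^4=\sum_\rho\dim\rho\cdot\operatorname{tr}\big((\hat u(\rho)^*\hat u(\rho))^2\big)\le\|u\|_2^2\max_\rho\|\hat u(\rho)\|_{\rm op}^2,$$
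and $\dim\rho\cdot\|\hat u(\rho)\|_{\rm op}^2\le\|u\|_2^2$. So a bounded $u$ on $\mathbf G$ with $\|u\|_{U^2}>0$ correlates with a matrix entry of an internal unitary representation $\rho$ of finite dimension.

Jordan's theorem says that a finite subgroup of $U(d)$ has an abelian normal subgroup of index $O_d(1)$. Hence $\rho(H)$ is abelian for some $H\in\mathfrak H$. Diagonalizing it shows that the entries of $\rho$ lie in $\mathcal A$. Thus a bounded $u$ with $E(u|\mathcal S)=0$ has $\|u\|_{U^2}=0$. Proposition 2.3 gives $\mathcal S=\mathcal F_1$.

We also note that a 1-bounded $u\in L^2(\mathcal F_1)$ can be approximated by $p\in\mathcal A$ with $|p|\le2$. To see this, compose any approximant with a polynomial in $z,\bar z$ that is uniformly close, on its range, to the nearest point map onto the unit disc.

**The case $k\ge2$.** Assume the result for $k-1$. By Theorem A it suffices to approximate $b\phi$, where $\phi$ is an internal unimodular character of order $k$, and $b$ is internal, 1-bounded and $\mathcal F_{k-1}$-measurable. Let $\mathbf G_0$ be the finite index subgroup that Theorem A gives for $\phi$.

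The families $(\bar\phi R_h\phi)_{h\in\mathbf G}$ and $(\bar\phi L_h\phi)_{h\in\mathbf G_0}$ consist of $\mathcal F_{k-1}$-measurable functions. Fix any positive error. If $k=2$, each member satisfies the hypothesis of Proposition 4.3(b) for some finite $C$. If $k\ge3$, then by (6) each member satisfies the hypothesis of Proposition 4.3(a) with $j=2k-3$, for some finite $C$.

For fixed $C$ these are internal conditions on $h$. By saturation, one $C$ works for all $h$. Apply Proposition 4.3 to both families in the finite groups. For any $0<\varepsilon<1/3$ we obtain $H\in\mathfrak H$ such that every member $\psi$ of either family satisfies
$$\Delta(\psi,N)\le\varepsilon,\qquad N=\gamma_{2k-2}H.$$
This remains true when $H$ is made smaller. So we may assume $H\le\mathbf G_0$. Since $c(k-1)+1\le2k-2$, we may also assume $\Delta(b,N)\le\varepsilon$.

Take $\chi$ from Lemma 4.4 and put $F=\phi_\chi P_Nb$. Then $\|b\phi-F\|_2\le2\varepsilon$, and $F$ is an eigenfunction of $\gamma_cH$ with character trivial on $\gamma_{c+1}H$. Both $\phi_\chi$ and $P_Nb$ are weighted averages of translates of $\mathcal F_k$-measurable functions. By Fubini's theorem they are orthogonal to $L^2(\mathcal F_k)^\perp$, so $F$ is $\mathcal F_k$-measurable. ∎

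*Proof of Theorem B.* Suppose the theorem fails for some $k$ and $\varepsilon$. Take an ultraproduct $(\mathbf G,f)$ of counterexamples with $C\to\infty$.

As $H$ decreases through $\mathfrak H$, the projections $P_{\gamma_{c(k)+1}H}$ increase strongly to a projection $P$, and $|Pf|\le1$. By (6), the range of $P$ contains $L^2(\mathcal F_k)$. So $\|f-Pf\|_{U^{k+1}}=0$.

Since $\|u\|_{U^n}^{2^n}\le\|u\|_2\|u\|_\infty^{2^n-1}$, some $H\in\mathfrak H$ satisfies $\|f-P_{\gamma_{c(k)+1}H}f\|_{U^{k+1}}<\varepsilon$. This contradicts the choice of the counterexamples. ∎

## 6. Proof of Theorem C

Put $\gamma_0H=H$, and identify $v\in\{0,1\}^n$ with a subset of $[n]$. Fix an ordering of the subsets of $[n]$ by increasing size. The Host–Kra cube group $Q^n(H)$ consists of the configurations
$$q_v=\prod_{S\subseteq v}g_S,\qquad g_S\in\gamma_{|S|}H.$$
The face $\{v_i=0\}$ of $q$ determines all $g_S$ with $i\notin S$. We use the following standard facts (see [GMV, Appendix A]).

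- $Q^n(H)$ is a subgroup of $H^{\{0,1\}^n}$, and the parametrization above is bijective.
- Splitting along any coordinate, $Q^n(H)=\{(p,pb):p\in Q^{n-1}(H),\ b\in B\}$ for a subgroup $B\le Q^{n-1}(H)$.
- In a filtered nilmanifold of degree $s$, the last vertex of an $(s+1)$-cube is a continuous function of the other vertices.

Define $[f]_n^{2^n}=\mathbb E_{q\in Q^n(H)}\prod_v\mathcal C^{|v|}f(q_v)$. We use the following known result.

**Theorem ([CS, Theorem 1.6] with [CGS, Theorem 1.1]).** *For all $s\ge1$ and $\eta>0$ there are $M$ and a finite list of filtered nilmanifolds of degree at most $s$ with the following property. If $H$ is a finite nilpotent group, $|f|\le1$ and $[f]_{s+1}\ge\eta$, then $|\langle f,F\circ g\rangle|\ge1/M$ for some $X$ in the list, some polynomial $g:H\to X$, and some 1-bounded $M$-Lipschitz $F$.*

Indeed, $H$ is a compact finite rank coset nilspace, so [CS] gives this with $X$ taken from a finite list of $s$-step compact finite rank nilspaces. By [CGS], each of these has a continuous injective morphism into a filtered nilmanifold of degree at most $s$. The admissible functions $F$ form a compact set, so they are uniformly approximated by restrictions of finitely many 1-bounded Lipschitz functions on that nilmanifold. This consequence is also noted in the introduction of [CGS].

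It remains to pass from $\|\cdot\|_{U^{k+1}}$ to $[\cdot]_{s+1}$.

**Lemma 6.1.** *Let $N_1,\dots,N_m$ be internal subgroups of $\mathbf G$. Call a function on $\mathbf G\times N_1\times\dots\times N_m$ $k$-ary if it is measurable in the $\sigma$-algebra generated by the bounded internal functions of $x$ and at most $k$ of the variables $g_j$. If $F\in L^\infty(\mathcal F_k)$, then $F(xg_1\cdots g_m)$ is $k$-ary.*

*Proof.* We use induction on $k$; the case $k=0$ is trivial. The product map preserves measure, so it suffices to treat generators of $\mathcal F_k$. By Proposition 2.3 and induction, we need only treat a frame $v$ generating an invariant module over $\mathcal F_{k-1}$.

As in Step 1 of Section 3, $R_hv=v\kappa_h$. By Lemma 2.1 we may regard $\kappa_g(y)$ as a bounded internal function on each $\mathbf G\times N_j$. Almost everywhere,
$$v(xg_1\cdots g_m)=v(x)\prod_{j=1}^m\kappa_{g_j}(xg_1\cdots g_{j-1}).$$
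By induction, for a.e. fixed $g_j$, the entries of the $j$-th factor are $(k-1)$-ary.

Apply Lemma 2.1 with $Y=N_j$, and with $\mathcal D$ the 1-bounded internal functions of $x$ and at most $k-1$ of $g_1,\dots,g_{j-1}$. An internal $u$ with $u(\cdot,g_j)\in\mathcal D$ for all $g_j$ is $k$-ary: split $N_j$ into finitely many internal pieces according to which variables are used. Hence each factor is $k$-ary. ∎

**Lemma 6.2.** *Let $H$ be finite. For $i\in[n]$, let $u_i$ be a 1-bounded function on $Q^n(H)$ that depends only on the face $\{v_i=0\}$. Then*
$$\Big|\mathbb E_qf(q_{[n]})\prod_iu_i(q)\Big|\le[f]_n.$$

*Proof.* Let $V_j=\{v:v_i=1\text{ for all }i>j\}$. Let $\lambda_j$ be the maximum, over all admissible $u_i$, of
$$\Big|\mathbb E_q\prod_{v\in V_j}\mathcal C^{|v|}f(q_v)\prod_{i>j}u_i(q)\Big|.$$
Since $\lambda_n=[f]_n^{2^n}$, it suffices to prove $\lambda_{j-1}^2\le\lambda_j$.

Write $q=(p,p')$ according to the faces $v_j=0$ and $v_j=1$. In the expression for $\lambda_{j-1}$, the product over $V_{j-1}$ is a function $\Phi(p')$, and $u_j$ is a function of $p$. Cauchy–Schwarz in $p$ gives
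$$\lambda_{j-1}^2\le\mathbb E_p\,\mathbb E_{p',p''\in pB}\,\Phi(p')\overline{\Phi(p'')}\prod_{i>j}u_i(p,p')\overline{u_i(p,p'')}.$$
Here $(p'',p')$ is uniform in $Q^n(H)$, and $p=p'b$ with $b\in B$ independent of it. For fixed $b$, the $i$-th factor depends only on the face $\{v_i=0\}$ of $(p'',p')$. Also $\Phi(p')\overline{\Phi(p'')}$ is the product over $V_j$. So the right side is at most $\lambda_j$. ∎

*Proof of Theorem C.* Put $c=c(k)$ and $n=s(k)+1$. By the quoted theorem, applied to $H/\gamma_{c+1}H$, it suffices to prove the following for some $M=M(k,\delta)$: there are $H\lhd G$ of index at most $M$ and $a\in G$ such that the function $y\mapsto(P_{\gamma_{c+1}H}f)(ay)$ on $H$ has $[\cdot]_n\ge1/M$.

Suppose not, and take an ultraproduct $(\mathbf G,f)$ of counterexamples with $M\to\infty$. Then $E(f|\mathcal F_k)\ne0$. So $\langle f,F\rangle\ne0$ for some $F$ as in Proposition 5.1, with subgroup $H$ and character $\chi$. Put $f'=P_{\gamma_{c+1}H}f$. Then
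$$\int_{\mathbf G\times Q^n(H)}f'(xq_{[n]})\overline{F(xq_{[n]})}=\langle f,F\rangle\ne0.$$

Since $\chi$ is $H$-invariant, $F(xyz)=\bar\chi(xzx^{-1})F(xy)$ for $y\in H$ and $z\in\gamma_cH$. Hence
$$F(xq_{[n]})=F\Big(x\prod_{|S|<c}g_S\Big)\prod_{|S|=c}\bar\chi(xg_Sx^{-1}).$$
By Lemma 6.1, this is an $L^2$ limit of sums of products of bounded internal functions of the following kind. Each depends only on $x$ and on variables $g_S$ whose sets $S$ together cover at most
$$\max(k(c-1),c)=s(k)<n$$
points. Each such function therefore depends only on $x$ and one face $\{v_i=0\}$.

It follows that there are 1-bounded internal functions $u_i$, depending on $x$ and the face $\{v_i=0\}$, with
$$\int f'(xq_{[n]})\prod_iu_i\ne0.$$
Return to the finite groups, fix the best value $x=a$, and apply Lemma 6.2. This contradicts the choice of the counterexamples.

If the groups have class at most $r$, then $g_S=1$ for $|S|>r$. Apply Lemma 6.1 directly to $F(xq_{[n]})$, and the same argument works with $n=kr+1$. ∎

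**Remark 6.3 (the converse).** Suppose $|f|\le1$ and $f$ has a correlation as in Theorem C, with $X$ of degree $s\ge1$. Put $n=s+1$. For $h_i\in H$, the configuration $(h_1^{v_1}\cdots h_n^{v_n})_v$ lies in $Q^n(H)$. So $F(g(h_1\cdots h_n))$ is a continuous function of the values of $g$ at the other vertices.

By the Stone–Weierstrass theorem, it is uniformly approximated by a sum of products of functions that each omit some $h_i$. By compactness of the set of admissible $F$, the bounds depend only on $X$, $M$ and the error. Multiply by $\prod_i1_H(h_i)$ and apply (1) to $f(a\,\cdot)$. This gives $\|f\|_{U^{s+1}}\gg_{X,M}1$.

## 7. Proof of Theorem D

The construction is inspired by the class 4 groups in the work of Eberhard and Shumyatsky [EbS] on probabilistic nilpotence.

Let $m=k-1$, and choose an integer $D>2\log_2C$. Let $V=V_1\oplus\dots\oplus V_{2m}$ with each $V_j=\mathbb F_2^D$, and write $w^{(j)}$ for the $j$-th component of $w\in V$. Let
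$$\mathfrak a=V\oplus V^{\otimes2}\oplus\dots\oplus V^{\otimes2m},$$
with tensor multiplication truncated above degree $2m$. Put $G=1+\mathfrak a$.

Define a linear functional on $V^{\otimes2m}$, using the dot product of $\mathbb F_2^D$, by
$$\Theta(w_1\otimes\dots\otimes w_{2m})=\prod_{i=1}^m\big(w_{2i-1}^{(2i-1)}\cdot w_{2i}^{(2i)}\big).$$
Write $x[a]$ for the degree $a$ part of $x\in G$, so that $x[0]=1$. Set $f(x)=(-1)^{\Theta(x[2m])}$.

**The norm is large.** We have
$$\Theta\big((x_1\cdots x_{m+2})[2m]\big)=\sum_{a_1+\dots+a_{m+2}=2m}\Theta\big(x_1[a_1]\otimes\dots\otimes x_{m+2}[a_{m+2}]\big).$$
A term with $a_j=0$ does not depend on $x_j$. There are $\ell=\binom{2m-1}{m+1}=\binom{2k-3}{k}$ other terms.

In each of these, the $m+1$ partial sums $a_1+\dots+a_j$ with $1\le j\le m+1$ are distinct elements of $\{1,\dots,2m-1\}$. This set has only $m$ odd elements, so one partial sum is even. The term therefore factors as $A(x_1,\dots,x_j)B(x_{j+1},\dots,x_{m+2})$.

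Apply the identity
$$(-1)^{AB}=\tfrac12\big(1+(-1)^A+(-1)^B-(-1)^A(-1)^B\big)$$
to each of these $\ell$ terms. This writes $f(x_1\cdots x_{k+1})$ as a linear combination of products of $\pm1$-valued functions that each omit a variable. The absolute values of the coefficients sum to at most $2^\ell$. By (1),
$$1=\mathbb E f(x_1\cdots x_{k+1})^2\le2^\ell\|f\|_{U^{k+1}}.$$

**The commutator.** Let $H\le G$ have index at most $C$. Its image under the homomorphism $x\mapsto x[1]$ is a subspace of $V$ of codimension at most $\log_2C$. This subspace meets each $V_j$ in dimension greater than $D/2$, and two such subspaces of $\mathbb F_2^D$ cannot be orthogonal. So there are $h_j\in H$ with $w_j=h_j[1]\in V_j$ and $w_{2i-1}\cdot w_{2i}=1$ for all $i$.

For $a\in\mathfrak a^i$ and $b\in\mathfrak a$, the group commutator satisfies
$$[1+a,1+b]\in1+(ab-ba)+\mathfrak a^{i+2}.$$
Hence $z=[h_1,\dots,h_{2m}]\in\gamma_{2m}H$ equals $1+\zeta$, where $\zeta\in V^{\otimes2m}$ is the iterated Lie bracket of $w_1,\dots,w_{2m}$.

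The tensor $w_1\otimes\dots\otimes w_{2m}$ occurs in $\zeta$ with coefficient 1, and $\Theta$ vanishes on every other ordering. So $\Theta(\zeta)=1$. Since $zx=xz=x+\zeta$, the element $z$ is central and $f(zx)=-f(x)$.

**Consequences.** For normal $H$ of index at most $C$ we get $P_{\gamma_{2k-2}H}f=0$. So $c(k)$ cannot be lowered in Theorem B.

A polynomial map from $H$ to a nilmanifold of degree $s$ is $\gamma_{s+1}H$-invariant. Indeed, a constant $(s+1)$-cube remains a cube when its last vertex is multiplied by an element of $\gamma_{s+1}H$, and in the nilmanifold the last vertex is determined by the others. So on every coset of $H$, the function $f$ is orthogonal to every nilsequence of degree at most $2k-3$. ∎
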